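# Condensation of charged hard spheres. First order phase transitions with Coulomb and dipolar forces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study mixtures of hard spheres in $\mathbb R^d$, $d\ge2$, which carry charges and multipoles. They interact through the full Coulomb potential and attract each other through a Kac pair potential of range $\gamma^{-1}$. We prove that every nondegenerate first order transition of the mean field limit persists for small positive $\gamma$. If ions of both signs are present, there is no restriction on the strength of the electrostatic forces. The same result holds for dipolar hard spheres without ions in $d\ge3$, below an explicit coupling. The proof combines a screening theorem for regions of arbitrary shape with a Peierls argument based on entropy inequalities.

## 1. Introduction

A basic model of a molten salt or an electrolyte is a gas of hard spheres in $\mathbb R^3$, with diameter $\sigma$ and charges $q_i=\pm q$, subject also to a weak van der Waals attraction. Two spheres which do not overlap have energy
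$$
\frac{q_iq_j}{|x_i-x_j|}-a\gamma^3J\big(\gamma(x_i-x_j)\big).\tag{1.1}
$$
Here $J$ is a probability density, for instance the uniform one on the unit ball, which gives a square well.

The liquid-vapour coexistence of such models has been studied by simulations and approximate theories [19, 20]; see [9] for background. Rigorous results on Coulomb systems include the thermodynamic limit [15], Debye screening in the dilute regime [5], and phase transitions on a lattice [10]. We know of no published proof of a phase transition for charged hard spheres in the continuum.

Without charges, Lebowitz and Penrose [14] derived the van der Waals transition in the limit $\gamma\to0$. At positive $\gamma$, Lebowitz, Mazel and Presutti [13] obtained a transition with a four body repulsion in place of the hard core. He, Jauslin, Lebowitz and Peled [11] obtained one for pair potentials modified along a grid of boxes. Other recent continuum examples are in [7, 18]. None of these works allows a non integrable interaction. We will prove:

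**Theorem 1.1.** *Let $J$ be the square well, or any kernel as in Section 2. For any $\beta,q,\sigma>0$ there is $a_c<\infty$ with the following property. For almost every $a>a_c$ and all small enough $\gamma>0$, the density of the gas (1.1) at inverse temperature $\beta$ is a discontinuous function of the chemical potential. The same holds if the charges are replaced by point dipoles of moment $\mu$ with $\beta\mu^2/\sigma^3<1/8$.*

The full result is Theorem 2.2. It locates the transition and the two densities. It also covers ions of different sizes and valences in a polar solvent of any strength. We do not determine the structure of the dense phase, and the case $a=0$ remains open.

The usual way to perturb mean field is to control a restricted ensemble for each phase, by an expansion or a uniqueness condition. No such control is available for a dense, strongly coupled plasma. Moreover, a contour does not decouple its interior from its exterior, since the electric field crosses it.

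We deal with the field first. We show that any random configuration, in a region of any shape, can be modified so that its field vanishes outside the region, at a free energy cost proportional to the surface. Screening by local vector fields goes back to [1, 21], and was developed at positive temperature for the one component plasma in [2]. Here the hard cores limit the charge available for screening, and the boundary may be rough. We therefore first excise the clusters of high field attached to the boundary. Their energy pays for the additional surface.

A screened region can then be inserted into a Gibbs state at another chemical potential. Shearer's entropy inequality turns this insertion into a lower bound on its free energy, in terms of the exact pressure. That bound replaces the analysis of restricted ensembles. The two scales of coarse graining, the phase indicators, and the use of nondegenerate minima to control boundary terms follow [13, 6].

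# Part I. Model and main results

## 2. The model and its mean field limit

### 2.1 Particles

Let $d\ge2$. We choose units in which $\beta=1$ and all diameters are at most $1$. There are finitely many species $s$. Each has a radius $a_s>0$, an activity $z_s>0$, a strength $v_s\in\mathbb R$, and a charge distribution $\eta_s$. The latter is a real distribution with compact support in the open ball of radius $a_s$, so point multipoles are allowed.

A particle consists of a center $x_i$, a species $s_i$ and an orientation in $SO(d)$. It carries the corresponding copy $\eta_i$ of $\eta_{s_i}$. A configuration $\omega$ is *admissible* if its balls do not overlap. We assume one of the following.

- **(I) Ions.** The total charges of the species take both signs and generate a discrete group $e\mathbb Z$, $e>0$. Neutral species are allowed.
- **(D) Dipoles.** Here $d\ge3$ and there is one species, with a point dipole of moment $\mu$ at its center. We require $\mu^2<d\,V_0$, where $V_0$ is the volume of the ball.

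Let $J$ be an even, bounded, Riemann integrable probability density. We assume that it is supported in the unit ball and bounded below by a positive constant near the origin. Put $J_\gamma(x)=\gamma^dJ(\gamma x)$, and let $G$ be the Coulomb kernel, $-\Delta G=\delta_0$. For $\alpha\ge0$ set
$$
H_{\rm el}=\sum_{i<j}\langle\eta_i,G*\eta_j\rangle,\qquad
K=-\alpha\sum_{i<j}v_{s_i}v_{s_j}J_\gamma(x_i-x_j),\qquad
M=\sum_iv_{s_i}.
$$
We write $M(W)$ when the last sum is restricted to centers in $W$.

Let $\Xi_N(h)$ be the grand canonical integral of $e^{-H_{\rm el}-K+hM}$ over admissible neutral configurations with centers in $[0,N)^d$. The activities are $z_s$ and the orientations are uniform. The pressure
$$
p_\gamma(h)=\lim_{N\to\infty}N^{-d}\log\Xi_N(h)
$$
exists by Proposition 6.1, and it is convex and Lipschitz. For $\alpha=0$ we call it $p_0(h)$.

### 2.2 Mean field

Let $f(m)=\sup_h\{hm-p_0(h)\}$. We say that $\alpha>0$ has a *nondegenerate coexistence point* $h_*$, with densities $m_-<m_+$, if there are $g_*\in\mathbb R$ and $\kappa>0$ such that
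$$
f(m)-\frac\alpha2m^2-h_*m\ \ge\ g_*+\kappa\Psi(m),\qquad \Psi(m):=\min_\pm(m-m_\pm)^2,\tag{2.1}
$$
for all $m$, with equality at $m_\pm$. Let $\alpha_c$ be the supremum of those $\alpha$ for which $f(m)-\alpha m^2/2$ is convex.

**Theorem 2.1.** *Almost every $\alpha>\alpha_c$ has a nondegenerate coexistence point. If all $v_s>0$, then $\alpha_c<\infty$.*

The proof is in Appendix A.

### 2.3 Main result

**Theorem 2.2.** *Assume (I) or (D), and (2.1). For every $\varepsilon>0$ and all small enough $\gamma>0$ there is $h_\gamma$ such that*
$$
|h_\gamma-h_*|\le\varepsilon,\qquad |p_\gamma'(h_\gamma-)-m_-|\le\varepsilon,\qquad |p_\gamma'(h_\gamma+)-m_+|\le\varepsilon .
$$

Theorem 1.1 follows by taking $v_s=1$ and $\alpha=\beta a$, and multiplying charges and moments by $\sqrt{4\pi\beta}$. Condition (D) then reads $24\beta\mu^2/\sigma^3<3$.

## 3. Screened states

### 3.1 Electric fields

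As in Onsager's argument [17], we convolve each $\eta_s$ with a smooth radial probability density, keeping the support inside the ball. This does not change the interaction of disjoint balls. The resulting charge density $\varrho_\omega$ is bounded, uniformly over admissible $\omega$. For finite neutral $\omega$,
$$
H_{\rm el}(\omega)=\min_{\operatorname{div}E=\varrho_\omega}\frac12\int|E|^2-\sum_ic_{s_i},
$$
where the $c_s$ are constant self energies.

Let $\pi$ be the Poisson process with activities $z_se^{c_s}$ and uniform orientations. From now on partition functions are integrals against the probability $\pi$. This subtracts the same constant from all pressures.

### 3.2 States and free energy

A *state* $X$, on $\mathbb R^d$ or on the torus $T=(\mathbb R/N\mathbb Z)^d$, is the law of a pair $(\omega,E)$ with $\omega$ admissible, $E\in L^2_{\rm loc}$ and $\operatorname{div}E=\varrho_\omega$. A state on $T$ is also a periodic state on $\mathbb R^d$.

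For bounded $W$, let $\omega_W$ be the set of particles with centers in $W$. Let $S(X,W)$ be the relative entropy of its law with respect to $\pi$, and set
$$
F(X,W)=S(X,W)+\frac12\,\mathbb E\int_W|E|^2 .
$$
We use three standard facts.

- **(S1)** $S$ is nonnegative, convex in $X$, increasing in $W$, and superadditive over disjoint sets.
- **(S2)** Let $\iota$ be a discrete random variable with Shannon entropy $H(\iota)$, and let $X_\iota$ be the conditioned states. Then $\sum_\iota\mathbb P(\iota)S(X_\iota,W)\le S(X,W)+H(\iota)$.
- **(S3)** If $X$ is translation invariant on $T$ and $W$ is a union of cubes of a grid, then $S(X,W)\le|W|N^{-d}S(X,T)$.

The last is Shearer's inequality for relative entropy with respect to a product measure [16]. It says that if every site lies in at most $k$ of the sets $W_i$, then $\sum_iS(X,W_i)\le kS(X,T)$. We apply it to the grid translates of $W$.

The periodic pressure $p_N$ is given by the Gibbs variational principle,
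$$
-N^dp_N(h)=\min_X\big\{F(X,T)+\mathbb E[K-hM]\big\}.\tag{3.1}
$$
The minimizer $X^h$ is the periodic Gibbs measure on neutral configurations, together with the field of least energy. It is translation invariant. The function $p_N$ is smooth and convex, with $p_N'(h)=N^{-d}\,\mathbb EM$.

### 3.3 The screening theorem

A state on $\mathbb R^d$ is *screened in $W$* if all its balls lie in $W$ and $E=0$ outside $W$. Independent states screened in disjoint regions can be superposed, and their free energies $F$ add. We write $|\partial W|$ for the surface area of $W$.

**Theorem 3.1.** *Assume (I) or (D). For every $\Lambda>0$ there are an integer $\ell$ and a constant $C$ such that the following holds. Let $X$ be any state on $\mathbb R^d$, and $W$ any finite union of cubes of the grid of side $\ell$. Then there is a state $Y$, screened in $W$ and coupled with $X$, such that*
$$
F(Y,W)+\Lambda\,\mathbb E\mathcal N\le F(X,W)+C|\partial W| .\tag{3.2}
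$$
*Here $\mathcal N$ is the number of particles added to or removed from $\omega_W$. Changes of orientation are not counted.*

Theorem 3.1 is proved in Part II. It is the only property of electrostatics that enters Part III, where we prove Theorem 2.2.

# Part II. The screening theorem

## 4. Ions

We assume (I). We will choose a number $A\ge1$, then an integer $k\ge30A^2$, and then a large integer $w$. Put $\ell=kw$. Grid cubes of side $\ell$ are called *boxes*, and those of side $w$ are called *cells*. Until the last step, the constants $C$ do not depend on $A,k,w,\Lambda$.

For a cell $c$, let $c^*$ be the concentric cube of side $7w$, and put $u_c=w^{-d}\mathbf 1_c$.

**Lemma 4.1.** *Let $g\in L^2$ vanish outside the intersection of $c^*$ with a coordinate slab of thickness $b$. There is a field vanishing outside $c^*$, with divergence $g-u_c\int g$ and squared $L^2$ norm at most $Cbw\|g\|^2$.*

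**Proof.** Let $\xi$ be a test function and $\xi_c$ its mean on $c$. By the trace and Poincaré inequalities, the integral of $(\xi-\xi_c)^2$ over a coordinate section of $c^*$ is at most $Cw\int_{c^*}|\nabla\xi|^2$. Hence
$$
\Big|\int g\,(\xi-\xi_c)\Big|\le C\sqrt{bw}\,\|g\|\,\|\nabla\xi\|_{L^2(c^*)} .
$$
The Riesz representation theorem gives the field. ∎

### 4.1 The cut

Fix $(\omega,E)$. A box $B\subset W$ is *hot* if $\int_B|E|^2\ge A\ell^d$. Let $\mathcal H$ be the union of the hot boxes joined to $W^c$ by a chain of touching hot boxes. Let $\Sigma$ be the closure of $W^c\cup\mathcal H$.

The *frontier* consists of the other boxes of $W$ which touch $\Sigma$. None of them is hot. If $\mathcal H$ has $\nu$ boxes and the frontier has $\nu'$, then
$$
\nu'\le C\big(\nu+\ell^{1-d}|\partial W|\big).\tag{4.1}
$$

Let $t(x)$ be the distance from $x$ to $\Sigma$ in the sup norm. The set $\{0<t<\ell\}$ lies in the frontier. By averaging, there is an integer $j\in[\ell/3,\ell/2]$ such that the shell $\Omega=\{j\le t\le j+3\}$ satisfies
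$$
\int_\Omega|E|^2\le CA\ell^{d-1}\nu' .
$$
We take the least such $j$.

When positive, $t(x)$ is the distance from some coordinate of $x$ to a multiple of $\ell$. So in each box $\Omega$ is covered by at most $4d$ coordinate slabs of thickness $3$. From now on $c$ ranges over the closed cells which meet $\Omega$. For these cells $c^*$ lies in the frontier, and
$$
\epsilon_c:=w^{d-1}+\int_{\Omega\cap c}|E|^2\le2A\ell^d,\qquad \sum_c\epsilon_c\le CA\ell^{d-1}\nu'.\tag{4.2}
$$

We *keep* the particles with $t(x_i)>j+2$, and write $\varrho_\omega=\varrho_{\rm kept}+\varrho_{\rm rest}$. Let $\chi=\min\{1,(t-j)_+\}$. It equals $1$ on the kept balls, so
$$
\operatorname{div}(\chi E)=\varrho_{\rm kept}+\psi,\qquad \psi:=\nabla\chi\cdot E+\chi\varrho_{\rm rest},\qquad|\psi|\le C(1+|E|)\mathbf 1_\Omega .
$$
In particular, with $q_c=\int_c\psi$,
$$
\|\psi\mathbf 1_c\|^2\le C\epsilon_c,\qquad q_c^2\le Cw^{d-1}\epsilon_c.\tag{4.3}
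$$

### 4.2 The new ions

We want to replace $\psi$ by actual particles. The next lemma makes this possible.

**Lemma 4.2.** *If $\mathcal C$ is a connected component of the union of the cells $c$, then $\int_{\mathcal C}\psi\in e\mathbb Z$.*

**Proof.** The function $\mathbf 1_{\mathcal C}$ is locally constant on $\Omega$, and $\chi\in\{0,1\}$ outside the open subset $\{j<t<j+1\}$ of $\Omega$. So $\exp(2\pi i\chi\mathbf 1_{\mathcal C})$ is Lipschitz, and it equals $1$ outside a compact set. Since $d\ge2$, it can be written as $\exp(2\pi i\theta)$ with $\theta$ real, Lipschitz and of compact support.

Then $\theta-\chi\mathbf 1_{\mathcal C}$ is integer valued, and $\nabla\theta=\mathbf 1_{\mathcal C}\nabla\chi$ almost everywhere. Integrating by parts,
$$
\int_{\mathcal C}\psi=-\int\theta\varrho_{\rm kept}-\int(\theta-\chi\mathbf 1_{\mathcal C})\varrho_{\rm rest}.
$$
On a kept ball, $\theta$ is continuous and integer valued, hence constant. On any other ball $\chi$ vanishes outside $\Omega$. There $\chi\mathbf 1_{\mathcal C}$ is continuous, so $\theta-\chi\mathbf 1_{\mathcal C}$ is a constant integer. Thus every particle contributes an integer multiple of its charge. ∎

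In each component choose a rooted spanning tree of touching cells. Start from the leaves. Round the charge of each cell down to a multiple of $e$ and pass the remainder to its parent. By Lemma 4.2 there is no remainder at the root. We obtain $\bar q_c\in e\mathbb Z$ such that $\bar q_c-q_c$ is the divergence of a flow on the trees, bounded by $e$ on each edge. In particular $|\bar q_c|\le|q_c|+C$.

Every $c$ has a *partner* cell $c'\subset c^*$ on which $t\le j$. To find it, move a point of $c\cap\Omega$ by $2w$ towards a nearest point of $\Sigma$. At most $7^d$ cells have the same partner. We cut each partner into $7^d$ equal slabs and give each $c$ its own slab.

By (I), there are finite groups of particles with total charges $e$ and $-e$. Each fits in a cube of fixed size, with room for every center to move in a small ball. In the slab of $c$ we place $|\bar q_c|/e$ such cubes, of the appropriate sign, in a layer of thickness
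$$
b_c\le C(1+|\bar q_c|w^{1-d}).
$$
By (4.2) and (4.3), $b_c\le C\sqrt{Ak^dw}$, so the layer fits when $w$ is large. We choose the centers uniformly in their small balls, and the orientations uniformly. The new balls overlap neither each other nor the kept balls.

Let $\varrho_c$ be the charge density of these particles. Then $\|\varrho_c\|^2\le C|\bar q_c|$, and
$$
b_c\|\varrho_c\|^2\le C\big(w^{d-1}+q_c^2w^{1-d}\big)\le C\epsilon_c.\tag{4.4}
$$

### 4.3 Proof of Theorem 3.1 in case (I)

*The field.* Write
$$
\sum_c\varrho_c-\psi=\sum_c(\varrho_c-\bar q_cu_c)-\sum_c(\psi\mathbf 1_c-q_cu_c)+\sum_c(\bar q_c-q_c)u_c .
$$
The last sum is a sum, over tree edges $\{c,\tilde c\}$, of bounded multiples of $u_{\tilde c}-u_c$. We apply Lemma 4.1 to every term, using (4.3) and (4.4). The cubes $c^*$ have bounded overlap. We thus get a field $E_1$, supported in the frontier, with divergence $\sum_c\varrho_c-\psi$ and
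$$
\|E_1\|^2\le Cw\sum_c\epsilon_c\le CAk^{-1}\ell^d\nu'.
$$

Let $Y$ be the law of the kept and new particles, with the field $\chi E+E_1$. It is screened in $W$. The function $\chi$ vanishes on $\mathcal H$, and the integral of $|E|^2$ over the frontier is at most $A\ell^d\nu'$. Since $k\ge A^2$, the Cauchy-Schwarz inequality gives
$$
\int|\chi E+E_1|^2\le\int_W|E|^2-A\ell^d\nu+C\ell^d\nu'.\tag{4.5}
$$

*The entropy.* Let $\iota=(\mathcal H,j)$. The set $\mathcal H$ is found by exploring from $W^c$, with one binary question for each of $\nu+\nu'$ boxes. Hence $H(\iota)\le\mathbb E(\nu+\nu')+\log\ell$.

Given $\iota$, the kept particles are the restriction of $\omega$ to a fixed set. The rest of $W$ has volume at most $\ell^d(\nu+\nu')$. On it, the law of the new particles given $(\omega,E)$ has density at most $\exp\{C\ell^d(\nu+\nu')\}$ with respect to $\pi$. The same bound therefore holds given $\iota$ and the kept particles. By the chain rule, (S1) and (S2),
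$$
S(Y,W)\le S(X,W)+C\ell^d\,\mathbb E(\nu+\nu')+\log\ell .
$$

*Conclusion.* We also have $\mathcal N\le C\ell^d(\nu+\nu')$. Together with (4.1) and (4.5), this gives
$$
F(Y,W)+\Lambda\,\mathbb E\mathcal N\le F(X,W)+\Big[C(1+\Lambda)-\frac A2\Big]\ell^d\,\mathbb E\nu+C(1+\Lambda)\ell|\partial W|+\log\ell .
$$
We choose $A$ so that the bracket is negative. This proves (3.2). ∎

## 5. Dipoles

We assume (D) and take $\ell=1$. No free charges are available, so we resample the orientations instead.

Let $u_i\in\mathbb S^{d-1}$ be the direction of the $i$-th dipole. Its smeared charge is $-\operatorname{div}[\mu u_i\vartheta(\cdot-x_i)]$, where $\vartheta$ is the smearing density. We take $\vartheta$ close to uniform on the ball, so that $\lambda:=\mu^2\int\vartheta^2<d$.

Keep the particles whose centers are at distance more than $1/2$ from $W^c$, and put
$$
P=\sum_{i\ \rm kept}\mu u_i\vartheta(\cdot-x_i),\qquad W_1=\{x:\operatorname{dist}(x,W^c)>1\}.
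$$
We decompose $L^2(W;\mathbb R^d)$ into three orthogonal subspaces, with projections $\Pi_1,\Pi_2,\Pi_3$:

- the closure of the gradients of functions in $C_c^\infty(W_1)$;
- the fields whose extension by zero is divergence free in $\mathbb R^d$;
- the orthogonal complement of these two.

**Lemma 5.1.** *As a quadratic form in $(u_i)$, $\|\Pi_3P\|^2$ has trace at most $C|\partial W|$.*

**Proof.** Let $P_i=\mu u\,\vartheta(\cdot-x_i)$, with $u$ a coordinate vector, and let $\phi=-G*P_i$. Put $a=\operatorname{div}\phi$ and $b_{kl}=\partial_l\phi_k-\partial_k\phi_l$. Then $P_i=\nabla a+\operatorname{div}b$, and $|a|+|b|\le C(1+|x-x_i|)^{1-d}$.

Take $\chi\in C_c^\infty(W_1)$ with values in $[0,1]$ and bounded gradient, equal to $1$ at distance more than $3$ from $W^c$. Then $\nabla(\chi a)$ lies in the first subspace. Since $b$ is antisymmetric, $\operatorname{div}(\chi b)$ lies in the second. Subtracting both from $P_i$, we get
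$$
\|\Pi_3P_i\|^2\le\|(1-\chi)P_i-a\nabla\chi-b\nabla\chi\|^2\le C\int_{W\cap\{\operatorname{dist}(x,W^c)\le3\}}\frac{dx}{(1+|x-x_i|)^{2d-2}} .
$$
The centers are separated and $2d-2>d$. So the sum over $i$ of the integrands is bounded. ∎

**Proof of Theorem 3.1 in case (D).** Given the kept centers, let $\mathcal Z$ be the average of $\exp\{-\frac12\|\Pi_1P\|^2\}$ over the orientations. Let $S_0$ be the relative entropy of the kept centers.

In $W_1$ we have $\operatorname{div}(E+P)=0$, and therefore $\int_W|E|^2\ge\|\Pi_1P\|^2$. The chain rule and the Gibbs variational principle give
$$
F(X,W)\ge S_0-\mathbb E\log\mathcal Z .
$$
Let $Y$ have the kept centers, orientations with density $\mathcal Z^{-1}\exp\{-\frac12\|\Pi_1P\|^2\}$, and the field $-(\Pi_1+\Pi_3)P$. This state is screened in $W$, and
$$
F(Y,W)\le S_0-\mathbb E\log\mathcal Z+\tfrac12\,\mathbb E\|\Pi_3P\|^2+C|\partial W| .
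$$
The last term is the entropy of the empty boundary layer.

Since the balls are disjoint, $\|\Pi_1P\|^2\le\lambda\sum_i|u_i|^2$ as quadratic forms. By Lemma B.1, the new orientations have mean zero and covariance at most $(d-\lambda)^{-1}$. Lemma 5.1 then gives $\mathbb E\|\Pi_3P\|^2\le C|\partial W|$. Finally $\mathcal N\le C|\partial W|$. ∎

# Part III. The Peierls argument

## 6. Coarse graining

### 6.1 The thermodynamic limit

Adding or removing a particle changes $K-hM$ by a bounded amount. The bound is uniform for $\gamma\le1$, for bounded $h$, and for configurations which are unions of at most four admissible ones. If $\Lambda$ exceeds this bound, the term $\Lambda\,\mathbb E\mathcal N$ in (3.2) pays for the change of $K-hM$ caused by screening.

**Proposition 6.1.** *The limit $p_\gamma(h)$ exists. With $\Lambda$ as above, it is also the limit of $p_N(h)$ along multiples of $\ell$. For every state $X$ and every grid cube $Q$ of side $L\in\ell\mathbb N$,*
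$$
F(X,Q)-h\,\mathbb EM(Q)\ge-p_0(h)L^d-CL^{d-1}.\tag{6.1}
$$

**Proof.** Let $-P_N$ be the infimum of $F+\mathbb E[K-hM]$ over states screened in $[0,N)^d$. A screened state is a trial state for both $\Xi_N$ and (3.1). Conversely, Theorem 3.1 applies to the Gibbs states of both problems. So, for $N\in\ell\mathbb N$, the numbers $\log\Xi_N$, $N^dp_N$ and $P_N$ differ by at most $C_\gamma N^{d-1}$.

Fill a large cube with independent copies of a screened state, and leave the remainder empty. This gives
$$
\liminf_{N'\to\infty}N'^{-d}P_{N'}\ge N^{-d}P_N-C_\gamma/N ,
$$
so the limit exists. Other values of $N$ are covered because the unnormalized $\Xi_N$ increases with $N$.

When $\alpha=0$ the copies do not interact, and $P_L\le p_0L^d$. With Theorem 3.1, this gives (6.1). ∎

### 6.2 The basic scales

From now on we assume (2.1). Let $\bar m$ bound $|M(Q)|/|Q|$ for all cubes of side at least $1$. We fix $\Lambda$, and hence $\ell$, so as to cover all fields with $|h-h_*|\le1+\alpha(\bar m+1)$.

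We use two nested grids.

- *Cubes* $Q$ have side $L\in\ell\mathbb N$, with $L\sim\gamma^{-1/2}$.
- *Blocks* $B$ have side $R\in L\mathbb N$, with $\gamma R$ tending to a positive constant. The constant is so small that $J_\gamma(x-y)\ge c\gamma^d$ for $x,y$ in the same block or in adjacent blocks.

Fix an integer $\rho$ with $\gamma^{-1}\le(\rho-1)R$ for all small $\gamma$. We work on $T$ with $N\in R\mathbb N$. For a union of blocks $W$, let $n(W)$ be the number of block faces in its boundary.

Constants do not depend on $\gamma$ or $N$. The symbol $o(1)$ denotes a quantity which vanishes when first $N\to\infty$ and then $\gamma\to0$.

For $x\in Q$ put $m(x)=m_Q=M(Q)/L^d$, and define
$$
\mathcal D(W,W')=\frac\alpha4\int_W\int_{W'}J_\gamma(x-y)\big(m(x)-m(y)\big)^2\,dy\,dx .
$$
Replacing the particles by the density $m$ in the Kac energy gives
$$
K=-\frac\alpha2\int_Tm^2+\mathcal D(T,T)+\sum_{Q,Q'}\delta(Q,Q'),\qquad\sum_{Q'}|\delta(Q,Q')|\le o(1)L^d.\tag{6.2}
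$$
The error $\delta(Q,Q')$ is symmetric and depends only on the particles in $Q\cup Q'$. It vanishes when the two cubes are farther apart than $\gamma^{-1}$. The bound holds because $J$ is Riemann integrable and $\gamma L\to0$. It only requires the configuration in each cube to be admissible.

### 6.3 The local excess

Let $\kappa'=\alpha\kappa/(\alpha+2\kappa)$. The *excess* of a union of blocks $\Gamma$ is
$$
\Phi(\Gamma)=\kappa'\int_\Gamma\Psi(m)+\mathcal D(\Gamma,T).
$$
It is additive over blocks, and $0\le\Phi(\Gamma)\le C|\Gamma|$.

**Lemma 6.2.** *For every state $X$ and every union of blocks $\Gamma$,*
$$
F(X,\Gamma)\ge\mathbb E\int_\Gamma\Big[g_*+h_*m+\frac\alpha2m^2+\kappa'\Psi(m)\Big]-\frac CL|\Gamma| .\tag{6.3}
$$

**Proof.** Since $p_0$ is the Legendre transform of $f$, (2.1) gives, for every $u$,
$$
p_0(h_*+\alpha u)\le-g_*+\frac\alpha2u^2-\inf_{m}\Big\{\frac\alpha2(m-u)^2+\kappa\Psi(m)\Big\}=-g_*+\frac\alpha2u^2-\kappa'\Psi(u).
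$$
In a cube $Q$, condition on $u=\lfloor Lm_Q\rfloor/L$, which takes at most $CL$ values. Apply (6.1) to the conditioned state, with $h=h_*+\alpha u$. By (S2) and $|u-m_Q|\le1/L$, we get (6.3) for $Q$. We then sum over the cubes, using (S1). ∎

Let $m_0=(m_-+m_+)/2$, and let $m_B$ be the mean of $m$ on a block $B$. The *phase indicator* $\tau(B)$ is $+$ if $m_B\ge m_0$, and $-$ otherwise.

**Lemma 6.3.** *For every block, $\int_B(m-m_{\tau(B)})^2\le C\Phi(B)$. If adjacent blocks $B,B'$ have different indicators, then $\Phi(B\cup B')\ge cR^d$.*

**Proof.** The lower bound on $J_\gamma$ gives $\int_B(m-m_B)^2\le C\mathcal D(B,B)$. Also, for every $x\in B$,
$$
(m_B-m_{\tau(B)})^2=\Psi(m_B)\le2\Psi(m(x))+2(m(x)-m_B)^2 .
$$
Integrating over $B$ proves the first claim. For the second, average over $x\in B$ and $y\in B'$ the inequality
$$
\tfrac13(m_+-m_-)^2\le(m(x)-m_{\tau(B)})^2+(m(x)-m(y))^2+(m(y)-m_{\tau(B')})^2,
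$$
and use the first claim and the lower bound on $J_\gamma$. ∎

**Lemma 6.4.** *Uniformly for $|h-h_*|\le1$, and for both signs,*
$$
p_N(h)\ge-g_*+(h-h_*)m_\pm-o(1),\tag{6.4}
$$
$$
N^{-d}\,\mathbb E_{X^h}\Phi(T)+(h-h_*)\big(m_\pm-p_N'(h)\big)\le o(1).\tag{6.5}
$$

**Proof.** Let $X$ be the periodic Gibbs state without Kac interaction, at the field $h^0=h_*+\alpha m_\pm$. Then
$$
N^{-d}\big[F(X,T)-h^0\,\mathbb EM\big]=-p_0(h^0)+o(1)\le f(m_\pm)-h^0m_\pm+o(1)=g_*-\frac\alpha2m_\pm^2+o(1).
$$
Comparing with (6.3), we get $\mathbb E(m_Q-m_\pm)^2=o(1)$. By (6.2), $N^{-d}\,\mathbb EK=-\alpha m_\pm^2/2+o(1)$. Using $X$ as a trial state in (3.1) gives (6.4).

For the state $X^h$, (6.2) and (6.3) give
$$
-p_N(h)\ge g_*-(h-h_*)p_N'(h)+N^{-d}\,\mathbb E\Phi(T)-o(1).
$$
Together with (6.4), this is (6.5). ∎

## 7. The free energy of an arbitrary region

The error in Lemma 6.2 is proportional to the volume, so we can use that lemma only near the contours. Elsewhere we need the exact pressure.

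For a union of blocks $W$, define
$$
K_W=-\frac\alpha2\int_Wm^2+\mathcal D(W,W)+\sum_{Q,Q'\subset W}\delta(Q,Q'),
$$
$$
\mathcal F_h(X,W)=F(X,W)+\mathbb E\big[K_W-hM(W)\big].
$$
Let $W^\partial$ be the set of points of $W$ within distance $\gamma^{-1}$ of $W^c=T\setminus W$. Then $|W^\partial|\le CR^dn(W)$.

**Theorem 7.1.** *Let $|h-h_*|\le1$ and $u\in\mathbb R$, and put $\theta=\mathbb E_{X^h}(m_Q-u)^2$. For every state $X$ on $T$ and every union of blocks $W$,*
$$
\mathcal F_h(X,W)\ge-p_N(h)|W|-\alpha\,\mathbb E_X\int_{W^\partial}(m-u)^2-C\big(\theta+o(1)\big)R^dn(W)-CN^{d-1}.
$$

**Proof.** Regard $W$ and $W^c$ as subsets of $[0,N)^d$. Each has surface area at most $R^{d-1}n(W)+2dN^{d-1}$. Take independent samples of $X$ and $X^h$. Screen the first in $W$ and the second in $W^c$. The superposition is a trial state for (3.1).

Consider the configuration before screening, which comes from $X$ on $W$ and from $X^h$ on $W^c$. By (6.2), its Kac energy is
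$$
K_W+K_{W^c}+2\mathcal D(W,W^c)+o(1)R^dn(W).
$$
So (3.1) and (3.2) give
$$
-N^dp_N(h)\le\mathcal F_h(X,W)+\mathcal F_h(X^h,W^c)+2\,\mathbb E\mathcal D(W,W^c)+o(1)R^dn(W)+CN^{d-1}.\tag{7.1}
$$
From $(m(x)-m(y))^2\le2(m(x)-u)^2+2(m(y)-u)^2$ we get
$$
2\,\mathbb E\mathcal D(W,W^c)\le\alpha\,\mathbb E_X\int_{W^\partial}(m-u)^2+C\theta R^dn(W).
$$

It remains to bound $\mathcal F_h(X^h,W^c)$. Consider the field energy in $W^c$, the variable $M(W^c)$, and
$$
-\frac\alpha2\int_{W^c}m^2+\mathcal D(W^c,T)+\sum_{Q\subset W^c}\sum_{Q'}\delta(Q,Q').
$$
By translation invariance, the expectation of each under $X^h$ is the fraction $|W^c|N^{-d}$ of the corresponding total. The displayed quantity is at least $K_{W^c}-o(1)R^dn(W)$. For the entropy we use (S3). Hence
$$
\mathcal F_h(X^h,W^c)\le-p_N(h)|W^c|+o(1)R^dn(W).
$$
Inserting the last two bounds in (7.1) proves the theorem. ∎

## 8. Contours

### 8.1 Three Gibbs states

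Let $\zeta\in(0,\varepsilon)$ be small; it is fixed below, independently of $\gamma$. Put $u_+=m_+-\zeta$ and $u_-=m_-+\zeta$.

By (6.5) we can choose $t_\gamma\to0$ such that, for large $N$,
$$
p_N'(h_*+t_\gamma)\ge m_+-t_\gamma,\qquad p_N'(h_*-t_\gamma)\le m_-+t_\gamma .
$$
So for small $\gamma$ there are fields $h^-\le h\le h^+$, depending on $N$ and within $t_\gamma$ of $h_*$, with
$$
p_N'(h^\pm)=u_\pm,\qquad p_N'(h)=m_0 .
$$
By convexity,
$$
I_\pm:=[p_N(h)-hu_\pm]-[p_N(h^\pm)-h^\pm u_\pm]\ge0 .
$$
Our aim is to show that $I_\pm\to0$ as $N\to\infty$, with $\gamma$ fixed.

Again by (6.5),
$$
\mathbb E_{X^{h'}}\Phi(T)=o(1)N^d\qquad\text{for }|h'-h_*|\le2t_\gamma.\tag{8.1}
$$
We have $(m-m_+)^2\le C\sqrt{\Psi(m)}+(m_+-m_-)(m_+-m)$, and similarly for $m_-$. Hence
$$
\mathbb E_{X^{h^\pm}}(m_Q-m_\pm)^2\le C\zeta+o(1).\tag{8.2}
$$

From now on, expectations refer to $X=X^h$. By (8.1), Lemma 6.3 and $p_N'(h)=m_0$,
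$$
\mathbb E\int_T|m-m_\tau|=o(1)N^d,\qquad\mathbb E|\{\tau=\pm\}|=\big(\tfrac12+o(1)\big)N^d.\tag{8.3}
$$

### 8.2 Erasing small contours

In this subsection and the next, distances are in the sup norm and in units of $R$. Let $k_*$ be an integer, fixed below, and put $k'=(k_*+1)\rho+1$.

Consider the closed faces which separate blocks with different indicators. Two such faces are *linked* if their distance is at most $k'$. The *contours* are the connected components for this relation. For $r\ge1$, a contour is *$r$-small* if it lies in an open cube of side $r$, and *$r$-large* otherwise. We always take $N$ much larger than $rR$.

Every $(d-2)$-dimensional face of the block grid lies in an even number of faces of a given contour. Since $d\ge2$, an $r$-small contour is therefore the boundary of a union of blocks inside its cube. We call this union its *interior*.

Reverse the sign of $\tau$ in the interior of each $r$-small contour, one after the other, and call the result $\tau_r$. The set $D_r$ of faces across which $\tau_r$ changes sign is the union of the $r$-large contours. No contour is $1$-small, so $\tau_1=\tau$.

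Let $\Gamma_k$ be the union of the blocks at distance at most $k\rho$ from $D_r$. We claim that
$$
\tau_r=\tau\quad\text{on }\Gamma_{k_*+1}.\tag{8.4}
$$
Indeed, the closed $k'$-neighbourhood of a large contour is connected and meets no other contour. It cannot lie in the interior of a small contour, so it is disjoint from every such interior.

**Lemma 8.1.** *There are constants $C_*,c_*>0$, depending on $k_*$, such that*
$$
H(\tau_r)\le\log2+C_*\,\mathbb E|D_r|+C_*(N/R)^de^{-c_*r},
$$
*where $|D_r|$ is the number of faces in $D_r$.*

**Proof.** The set $D_r$ determines $\tau_r$ up to a global sign. A large contour has more than $r/(k'+1)$ faces. For some $C'$, at most $e^{C'j}$ linked sets of $j$ faces contain a given face. By the Gibbs inequality, with $\lambda=C'+1$,
$$
H(D_r)\le\lambda\,\mathbb E|D_r|+\log\sum_De^{-\lambda|D|}\le\lambda\,\mathbb E|D_r|+d(N/R)^d\sum_{j>r/(k'+1)}e^{-j}.
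$$
Here $D$ ranges over unions of large contours. We bounded the sum over $D$ by the product of $1+e^{-\lambda|D'|}$ over all possible large contours $D'$. ∎

### 8.3 Choice of the cut

Put $\mathfrak b=R^d\,\mathbb E|D_r|$ and $\mathfrak a_k=\mathbb E\Phi(\Gamma_k)$. By Lemma 6.3 and the bound $\Phi(\Gamma)\le C|\Gamma|$,
$$
c_0\mathfrak b\le \mathfrak a_0\le \mathfrak a_k\le C(k+1)^d\mathfrak b .\tag{8.5}
$$

For $k\le k_*$ let $U_\pm=\{\tau_r=\pm\}\setminus\Gamma_k$. The sets $U_\pm^\partial$ lie in $\Gamma_{k+1}\setminus\Gamma_k$. So (8.4) and Lemma 6.3 give
$$
\alpha\sum_\pm\mathbb E\int_{U_\pm^\partial}(m-m_\pm)^2\le C_1(\mathfrak a_{k+1}-\mathfrak a_k).\tag{8.6}
$$
The constants in (8.5) and (8.6) do not depend on $k_*$ or $r$.

We claim that, if $k_*$ is large enough, there is always a deterministic $k\le k_*$ with
$$
C_1(\mathfrak a_{k+1}-\mathfrak a_k)\le \mathfrak a_k/2 .\tag{8.7}
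$$
Otherwise $\mathfrak b>0$ and $\mathfrak a_{k_*+1}\ge(1+1/(2C_1))^{k_*+1}c_0\mathfrak b$, which contradicts (8.5) for large $k_*$.

We now fix such a $k_*$, and allow constants to depend on it. We choose $k$ as in (8.7) and write $\Gamma=\Gamma_k$. Then $T$ is the disjoint union of $U_+$, $U_-$ and $\Gamma$, and
$$
|\Gamma|+R^dn(U_+)+R^dn(U_-)\le CR^d|D_r|\le C\Phi(T).\tag{8.8}
$$

### 8.4 The Peierls inequality

Let $y_r$ be the expected fraction of $T$ covered by interiors of $r$-small contours.

**Proposition 8.2.** *There is $c_1>0$ such that the following holds for $\zeta$ small and then $\gamma$ small, uniformly in $r$. If $N$ is large and $y_r\le c_1\zeta$, then*
$$
\tfrac14(I_++I_-)N^d+\tfrac{c_0}8R^d\,\mathbb E|D_r|\le C(N/R)^de^{-c_*r}+CN^{d-1}.\tag{8.9}
$$

**Proof.** Condition on $\tau_r$, and let $X'$ be the conditioned state. By (S2) and (3.1), the average of $\mathcal F_h(X',T)$ is at most $-N^dp_N(h)+H(\tau_r)$.

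Under $X'$ the sets $U_\pm$ and $\Gamma$ are fixed. We split $F$ by (S1) and $K$ by (6.2), dropping nonnegative parts of $\mathcal D$. On $\Gamma$ we use (6.3), (6.4) and $h-h_*=o(1)$. This gives
$$
\mathcal F_h(X',T)\ge\sum_\pm\mathcal F_h(X',U_\pm)-p_N(h)|\Gamma|+\mathbb E_{X'}\Phi(\Gamma)-o(1)R^d|D_r| .
$$

On $U_\pm$ we change the field. By the definition of $I_\pm$,
$$
\begin{aligned}
\mathcal F_h(X',U_\pm)+p_N(h)|U_\pm|={}&\big[\mathcal F_{h^\pm}(X',U_\pm)+p_N(h^\pm)|U_\pm|\big]\\
&+I_\pm|U_\pm|+(h^\pm-h)\,\mathbb E_{X'}\int_{U_\pm}(m-u_\pm).
\end{aligned}
$$
We bound the bracket by Theorem 7.1, with $u=m_\pm$. Then we average over $\tau_r$ and use (8.2) and (8.6)–(8.8). The result is
$$
H(\tau_r)\ge\sum_\pm\Big[I_\pm\,\mathbb E|U_\pm|+(h^\pm-h)\,\mathbb E\int_{U_\pm}(m-u_\pm)\Big]+\frac{\mathfrak a_k}2-C(\zeta+o(1))\mathfrak b-CN^{d-1}.\tag{8.10}
$$
Fix $\zeta$ so that $C\zeta\le c_0/8$. By (8.5), for small $\gamma$ the terms containing $\mathfrak a_k$ and $\mathfrak b$ add up to at least $c_0\mathfrak b/4$.

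The sets $U_\pm$ and $\{\tau=\pm\}$ differ only in $\Gamma$ and in the interiors of small contours. By (8.1) and (8.8), $\mathbb E|\Gamma|=o(1)N^d$. So (8.3) gives
$$
\pm\,\mathbb E\int_{U_\pm}(m-u_\pm)\ge\Big(\frac\zeta2-Cy_r-o(1)\Big)N^d,\qquad \mathbb E|U_\pm|\ge\Big(\frac12-y_r-o(1)\Big)N^d .
$$
For small $c_1$, the first bound is nonnegative and the second is at least $N^d/4$. Since $\pm(h^\pm-h)\ge0$, we may drop the terms containing $h^\pm-h$ from (8.10).

Finally we apply Lemma 8.1, with $\gamma$ so small that $c_0R^d/8\ge C_*$. This gives (8.9). ∎

### 8.5 Proof of Theorem 2.2

A contour which is $2r$-small but not $r$-small belongs to $D_r$, and its interior has at most $(2r)^d$ blocks. So whenever (8.9) holds,
$$
y_{2r}\le y_r+(2r)^d(R/N)^d\,\mathbb E|D_r|\le y_r+Cr^d\big(R^{-d}e^{-c_*r}+N^{-1}\big).
$$
We have $y_1=0$. Take $\gamma$ so small that
$$
CR^{-d}\sum_{r=1,2,4,\dots}r^de^{-c_*r}\le c_1\zeta/2,
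$$
and fix it. By induction, $\limsup_Ny_r\le c_1\zeta/2$ for every dyadic $r$, so (8.9) holds for that $r$ and all large $N$. Hence $\limsup_NI_\pm\le Ce^{-c_*r}$ for every dyadic $r$, and $I_\pm\to0$.

Let $h_\gamma$ be a limit point of $h$ as $N\to\infty$. Then $|h_\gamma-h_*|\le t_\gamma$. The field $h^\pm$ minimizes $h'\mapsto p_N(h')-h'u_\pm$, and $I_\pm$ is the amount by which the value at $h$ exceeds this minimum. Moreover $p_N\to p_\gamma$ uniformly on $[h_*-1,h_*+1]$. Therefore $h_\gamma$ minimizes both convex functions $p_\gamma(h')-h'u_\pm$. This means that
$$
p_\gamma'(h_\gamma-)\le m_-+\zeta,\qquad p_\gamma'(h_\gamma+)\ge m_+-\zeta .
$$

For the opposite bounds, (8.1) shows that $p_N'$ lies in $[m_--o(1),\,m_++o(1)]$ throughout $[h_*-2t_\gamma,\,h_*+2t_\gamma]$. The same bounds then hold for the one sided derivatives of $p_\gamma$ at $h_\gamma$. Since $\zeta<\varepsilon$, the theorem follows. ∎

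# Part IV. Appendices

## A. Mean field

**Proof of Theorem 2.1.** The function $f$ is convex and lower semicontinuous, and it is finite only on a bounded interval. Put $g_\alpha(m)=f(m)-\alpha m^2/2$. Call $[a,b]$, with $a<b$, an *$\alpha$-interval* if $a$ and $b$ are the extreme contact points of a supporting line of $g_\alpha$. Such an interval exists for every $\alpha>\alpha_c$.

Fix $\alpha_1>\alpha_c$ and an $\alpha_1$-interval $[a,b]$. Let $\alpha>\alpha_1$. On $(a,b)$, the function $g_\alpha$ exceeds its chord by at least $(\alpha-\alpha_1)(m-a)(b-m)/2$. So it is strictly above its convex envelope there, and $[a,b]$ lies in a unique $\alpha$-interval $[m_-(\alpha),m_+(\alpha)]$. By the same argument these intervals increase with $\alpha$. Hence both endpoints are differentiable at almost every $\alpha>\alpha_1$.

Fix such an $\alpha$ and write $m_\pm=m_\pm(\alpha)$. Let $g\ge0$ be $g_\alpha$ minus its supporting line through $m_\pm$. For small $t\ne0$, the supporting line at $\alpha+t$ gives a quadratic polynomial $q_t\le g$ with leading coefficient $t/2$, which touches $g$ at $m_\pm(\alpha+t)$. Thus
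$$
q_t(m_\pm)\le0\le q_t\big(m_\pm(\alpha+t)\big).
$$
So $q_t$ has zeros $x_\pm$ with $|x_\pm-m_\pm|\le C|t|$, and
$$
g(m)\ge\frac t2(m-x_-)(m-x_+).
$$

Let $m\ne m_\pm$ be in the domain of $f$. Take $|t|=c\sqrt{\Psi(m)}$, with $c$ a small constant, and give $t$ the sign of $(m-m_-)(m-m_+)$. Then $m-x_\pm$ has the sign of $m-m_\pm$ and at least half its size. We obtain
$$
g(m)\ge c\,(m_+-m_-)\Psi(m)/16,
$$
which is (2.1). Letting $\alpha_1$ decrease to $\alpha_c$ along a sequence proves the first claim.

Now suppose that all $v_s>0$. The empty configuration shows that $p_0$ is bounded below. A nonempty screened state of finite free energy, repeated periodically, shows that $p_0(h)\to\infty$ as $h\to\infty$. So $p_0$ is not affine, and $f$ is finite on an interval of positive length. On that interval $g_\alpha$ is not convex for large $\alpha$. ∎

## B. A covariance bound

The following argument is due to Bauerschmidt and Bodineau [3].

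**Lemma B.1.** *Let $u=(u_i)$ be unit vectors in $\mathbb R^d$, with density proportional to $\exp\{-\frac12\langle u,\mathcal Qu\rangle\}$ with respect to the uniform measure. Suppose $0\le\mathcal Q\le\lambda<d$. Then $u$ has mean zero and covariance at most $(d-\lambda)^{-1}$.*

**Proof.** The mean vanishes by symmetry. Let $\lambda<\lambda'<d$. Since $|u|^2$ is constant, the density is proportional to the mean of $e^{\langle\xi,u\rangle}$, where $\xi$ is a centered Gaussian vector with covariance $\lambda'-\mathcal Q$. Consider the resulting joint law of $(u,\xi)$.

Given $\xi$, the $u_i$ are independent, and each is an exponential tilt of the uniform measure on the sphere. Such a tilt has covariance at most $1/d$ [8, Theorem D.2]. Hence the marginal of $\xi$ has density $e^{-V}$ with $\operatorname{Hess}V\ge1/\lambda'-1/d$. For the same reason, the map $\xi\mapsto\mathbb E[u\mid\xi]$ is $1/d$-Lipschitz.

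The Brascamp-Lieb inequality [4] states that $\operatorname{Var}\phi\le c^{-1}\,\mathbb E|\nabla\phi|^2$ when $\operatorname{Hess}V\ge c>0$. It gives
$$
\operatorname{Cov}(u)\le\frac1d+\frac1{d^2}\Big(\frac1{\lambda'}-\frac1d\Big)^{-1}=\frac1{d-\lambda'}.
$$
We conclude by letting $\lambda'$ decrease to $\lambda$. ∎
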